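\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\def\geq{\geqslant}
\def\leq{\leqslant}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\O{{\mathcal O}}
\def\N{{\mathcal N}}
\def\M{{\mathcal M}}
\def\K{{\mathcal K}}
\def\R{{\mathcal R}}
\def\Q{{\mathcal Q}}
\def\T{{\mathcal T}}
\def\*{\otimes}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Quot}{Quot}

\begin{document}

\title{Gaussian maps and curves on regular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

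\begin{abstract}
We extend the characterization of hyperplane sections by Gaussian maps from $K3$ surfaces to regular surfaces of any Kodaira dimension. For a class of polarized curves containing all smooth hypersurface sections of large degree of every surface, we prove that a curve is $k$-extendable if and only if its Gaussian map has corank at least $k$. We also characterize curves on Enriques surfaces by means of a Gauss--Prym map.
\end{abstract}

\maketitle

\section{Introduction}

Let $C\subset\PP^r$ be a smooth complex curve of genus $g\geq2$, embedded by a complete linear system $|L|$. An \emph{extension} of $C$ is a variety $X\subset\PP^{r+k}$ of dimension $k+1$ with $X\cap\PP^r=C$ as schemes. It is \emph{nontrivial} if it is not a cone, and then $C$ is called \emph{$k$-extendable}. By the theorem of Zak and L'vovski \cite{Lv}, a nontrivial extension can exist only if the \emph{Gaussian map}
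\[
\Phi_L:\ker\bigl(H^0(L)\*H^0(K_C)\to H^0(K_C+L)\bigr)\longrightarrow H^0(2K_C+L),
\]
given by $\sum v_i\*\alpha_i\mapsto\sum\alpha_i\,dv_i$, is not surjective. For $L=K_C$ this is the obstruction to lying on a $K3$ surface found by Wahl \cite{W1}, cf.\ also \cite{BM}.

For canonical curves the converse holds as soon as $g\geq11$ and $\Cliff(C)\geq3$. Wahl \cite{W2} reduced it to a vanishing conjecture, which was proved by Arbarello, Bruno and Sernesi \cite{ABS}. Ciliberto, Dedieu and Sernesi \cite{CDS} then constructed a universal extension, and described the fibers of the moduli map for $K3$ curves. A new proof of Wahl's reduction is given in \cite{ABL}. For other polarizations, Ciliberto and Dedieu \cite{CD} prove the converse for pluricanonical curves and for certain hyperelliptic and genus $3$ curves, by classifying the relevant surfaces. They also show that the first order extensions provided by $\Phi_L$ can be obstructed. All these results concern curves with $\deg L\geq2g-2$, so that the surfaces have Kodaira dimension at most zero. We know of no general converse when $\deg L<2g-2$, as is the case for all hyperplane sections of surfaces of general type. For Enriques surfaces, a characterization in terms of Gaussian maps was asked for by Ciliberto, Dedieu, Galati and Knutsen \cite[\S1]{CDGK}.

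In this paper we prove the converse in a range that includes curves on surfaces of every Kodaira dimension. Call a pair $(C,L)$ \emph{admissible} if there is an integer $N$ such that:
\begin{itemize}
\item[(A1)] $\gon(C)\leq N/2$ and $\deg L\geq2g-2-N/10$;
\item[(A2)] $h^0(M)\leq N/300$ for every line bundle $M$ of degree at most $N$;
\item[(A3)] every effective divisor $Z$ of degree at most $N/10$ imposes at least $\frac{19}{20}\deg Z$ conditions on $|L|$.
\end{itemize}
These conditions involve only the Brill--Noether theory of $(C,L)$. They allow $h^1(L)$ to be arbitrarily large, and $2g-2-\deg L$ to be a fixed fraction of $g$ even when the gonality is bounded, cf.\ Remark \ref{rem:range}.

\begin{theorem}\label{thm1}
Let $(C,L)$ be admissible and set $c=\cork\Phi_L$. Then $L$ is very ample, and $C\subset\PP^r$ is $k$-extendable if and only if $k\leq c$.

More precisely, $C$ has a normal, arithmetically Cohen--Macaulay extension $X\subset\PP^{r+c}$ with the following property. Up to projectivities fixing $\PP^r$ pointwise, the nontrivial extensions of $C$ are the sections of $X$ by the linear spaces containing $\PP^r$, and each of them occurs once.
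\end{theorem}

Thus $\PP((\coker\Phi_L)^\vee)$ parametrizes the surfaces, other than cones, having $C$ as a hyperplane section. These are normal with $h^1(\O)=0$ and $h^2(\O)=h^1(L)$. As in the $K3$ case, they may be singular. Since an extension of an extension of $C$ is an extension of $C$, we obtain at once a statement in any dimension.

\begin{corollary}
Let $Y$ be a projective variety of dimension $n$, not a cone, having an admissible, linearly normal curve section $(C,L)$. Then $Y$ is $k$-extendable if and only if $k\leq\cork\Phi_L-n+1$.
\end{corollary}

The next result says that Theorem \ref{thm1} applies to every regular surface, and that the Gaussian map provides local equations for the image of the moduli map $(S,C)\mapsto(C,\O_C(C))$.

\begin{theorem}\label{thm2}
Let $S$ be a smooth projective surface with $q(S)=0$ and let $H$ be very ample. For $m\gg0$ the following holds for every smooth $C\in|mH|$, with $L=\O_C(C)$.

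(i) The pair $(C,L)$ is admissible, $\cork\Phi_L=1$, and $S$ is the only nontrivial extension of $C$.

(ii) Let $(C_b,L_b)$ be a family over a smooth pointed curve, with $(C_0,L_0)=(C,L)$ and $h^0(L_b)$ constant. Then $\Phi_{L_b}$ is nonsurjective for all $b$ near $0$ if and only if, near $0$, the $(C_b,L_b)$ are hyperplane sections of a smooth family of surfaces $S_b$ with $S_0=S$.
\end{theorem}

For Enriques surfaces one further condition rules out all degenerate extensions. Let $(C,\eta)$ be a Prym curve with $\Cliff(C)\geq5$, and consider the \emph{Gauss--Prym map}
\[
\mu_\eta:H^0(K_C)\*H^0(K_C+\eta)\longrightarrow H^0(3K_C+\eta),\qquad\alpha\*\beta\longmapsto\alpha\,d\beta-\beta\,d\alpha.
\]
As recalled in \S\ref{sec:enr}, an element $e\in(\coker\mu_\eta)^\vee$ is a homomorphism from $K_C+\eta$ to the normal bundle of the canonical curve $C\subset\PP^{g-1}$. Let $I_e$ be the space of quadrics containing the canonical curve whose derivative along $e$ vanishes.

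\begin{theorem}\label{thm3}
Assume that $\Cliff(C)\geq5$ and that $\eta$ is not pulled back from an elliptic curve. Then $C$ lies on a smooth Enriques surface $S$ with $K_S|_C\simeq\eta$ if and only if there is a nonzero $e\in(\coker\mu_\eta)^\vee$ such that $C$ is an irreducible component of the intersection of the quadrics in $I_e$.
\end{theorem}

This answers the question of \cite{CDGK} for these curves. Unlike the characterization of $K3$ curves in \cite{ABS}, it involves no limits of surfaces. The condition on quadrics is close to the one by which \cite{ABL} distinguishes ribbons on abelian surfaces from ribbons on Nikulin surfaces.

The strategy for Theorem \ref{thm1} is as follows. The obstructions to extending $C$ order by order are annihilated by the quadrics containing $C$, see \S\ref{sec:gen}; this part follows \cite{W2,CDS,ABL}. In \S\ref{sec:coh} we show that only the zero class is so annihilated, provided $L$ has a suitable decomposition $A+B$. The idea is to trade quadrics, which are relations between $L$ and $L$, for relations between $L+A$ and $L-A$, which have explicit generators. The decomposition is constructed in \S\ref{sec:pencil}. There we start from a multiple of the gonality pencil, and repeatedly add a base point and smooth it, until a numerical invariant of $L-A$ stops decreasing. Theorems \ref{thm1} and \ref{thm2} are proved in \S\ref{sec:proofs}. Theorem \ref{thm3} is proved in \S\ref{sec:enr}, where we apply \cite{ABS,CDS} to the double cover in place of Theorem \ref{thm1}, in order to reach small Clifford index.

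We have not tried to optimize the constants in (A1)--(A3). Two questions remain open. Can the degree bound be lowered to $(1+\varepsilon)g$? Is there an analogue for irregular surfaces, whose hyperplane sections are not linearly normal?

\section{Admissible pairs}\label{sec:adm}

We use additive notation for line bundles. If $B$ is globally generated, $M_B$ denotes the kernel of $H^0(B)\*\O_C\to B$. Its fiber at $p$ is $H^0(B-p)$, and the bundles $\wedge^iM_B\*B$ are globally generated, by the Koszul complex. Note that (A2) implies $\gon(C)\geq3$, and that the inequality in (A3) reads
\begin{equation}\label{eq:A3}
h^1(L-Z)\leq h^1(L)+\tfrac1{20}\deg Z.
\end{equation}

\begin{lemma}\label{lem:ample}
Let $H$ be very ample on a smooth projective surface $S$. For $m\gg0$ and every smooth $C\in|mH|$, the pair $(C,\O_C(C))$ is admissible.
\end{lemma}

\begin{proof}
Fix an integer $\nu\geq\max\{2H^2,10K_S\cdot H\}$ and set $N=\nu m$. Then (A1) holds. We claim that for $m\gg0$ all line bundles $M$ on $C$ of degree at most $N$ satisfy $h^0(M)\leq\nu'$, with $\nu'$ independent of $m$ and $C$. The argument is the one of Reider and Lazarsfeld, cf.\ \cite{La2}.

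We may assume that $M$ is nontrivial and generated by two sections. The kernel $F$ of $\O_S^2\to M$ is a vector bundle with $c_1=-C$ and $c_2=\deg M<C^2/4$. By Bogomolov's theorem it has a saturated subsheaf $\O_S(-D)$ with $2D\cdot C<C^2$, and then $\deg M\geq D\cdot(C-D)$. The inclusion $\O_S(-D)\to\O_S^2$ shows that $D$ is effective. This inclusion does not vanish along $C$, because $D\cdot C<C^2$. Hence it induces a nonzero map $\O_C(-D)\to\ker(\O_C^2\to M)=M^{-1}$, and $h^0(M)\leq h^0(\O_C(D))$. The Hodge index theorem gives $2D^2\leq D\cdot C$, whence $D\cdot C\leq2N$ and $D\cdot H\leq2\nu$. So $D$ varies in a bounded family. For $m\gg0$ we therefore have $h^1(\O_S(D-C))=0$, and $h^0(\O_C(D))\leq h^0(\O_S(D))$ is bounded, as claimed.

This gives (A2). A divisor $Z$ of degree at most $m+1$ imposes independent conditions on $|mH|$. If $m+1<\deg Z\leq N/10$, then $h^1(\O_C(C)-Z)=h^0(K_S|_C+Z)\leq\nu'\leq\frac1{20}\deg Z$. This gives (A3).
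\end{proof}

\begin{remark}\label{rem:range}
(a) Let $N=\lfloor g/300\rfloor\geq1200$, and assume that $C$ has no morphism of degree $2,\ldots,600$ onto a curve. Then (A2) holds. Indeed, a $g^s_N$ with $s+1>N/300$ has $s-1>N/600$, so it is birational, and Castelnuovo's bound gives the contradiction $g\leq N^2/(2s-2)<300N$. If moreover $h^1(L)\geq2$, then (A1) reduces to $\deg L\geq2g-2-N/10$.

(b) Condition (A3) can be achieved by an inner projection. Assume (A1), (A2) and $\deg L\geq2g-2-N/30$. Let $Z$ maximize $h^1(L-Z)-\frac1{20}\deg Z$ among effective divisors of degree at most $N/2$. Then $\deg Z\leq N/15$ by (A2), and $(C,L-Z)$ is admissible.
\end{remark}

\section{Generalities on extensions}\label{sec:gen}

Let $L$ be very ample and $V=H^0(L)$. Denote by $\N$ the normal bundle of $C\subset\PP^r$ and by $I_2$ the space of quadrics containing $C$. The map $V\*H^0(K_C)\to H^0(K_C+L)$ is surjective by a theorem of Castelnuovo, cf.\ \cite[Thm.~2.1]{CD}. Hence $H^0(\T_{\PP^r}(-1)|_C)=V^\vee$. The map $H^1(\T_C(-1))\to H^1(\T_{\PP^r}(-1)|_C)$ is the transpose of $\Phi_L$, so the normal sequence gives
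\begin{equation}\label{eq:coker}
H^0(\N(-1))/V^\vee\simeq(\coker\Phi_L)^\vee.
\end{equation}
We say that $(C,L)$ has \emph{property} (Q) if:
\begin{itemize}
\item[(Q1)] $L$ is very ample and normally generated, and $I_2$ generates $\N^\vee(2)$;
\item[(Q2)] for all $n\geq2$ one has $H^0(\N(-n))=0$, and the natural map $H^1(\N(-n))\to I_2^\vee\*H^1(\O_C(2-n))$ is injective.
\end{itemize}

\begin{lemma}\label{lem:M}
Let $W\to I_2$ be a linear map such that $W\*\O_C\to\N^\vee(2)$ is surjective, with kernel $\M$. Assume that the restriction $W^\vee\to\Hom(\M,\O_C)$ is bijective and that $\Hom(\M,L^{-1})=0$. Then (Q2) holds. If $W=I_2$, the converse is also true.
\end{lemma}

\begin{proof}
Take cohomology in $0\to\N(-n)\to W^\vee\*\O_C(2-n)\to\M^\vee(2-n)\to0$, and note that $\M^\vee(2-n)\subset\M^\vee(-1)$ for $n\geq3$.
\end{proof}

In particular, (Q) is an open condition in families with $h^0(L)$ constant and $2L$ nonspecial.

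\begin{proposition}\label{prop:ext}
If $(C,L)$ has property (Q), the conclusions of Theorem \ref{thm1} hold.
\end{proposition}

\begin{proof}
Write $\PP^r=\{t_1=\cdots=t_k=0\}\subset\PP^{r+k}$, set $T=\langle t_1,\ldots,t_k\rangle$, and let $P_n$ be the $n$-th infinitesimal neighbourhood of $\PP^r$. An \emph{extension of order $n$} is a subscheme $C_n\subset P_n$ restricting to $C$, whose associated graded sheaf for the ideal $(T)$ is $\bigoplus_{i\leq n}\O_C(-i)\*\Sym^iT$. On each standard affine chart this is an embedded deformation of $C$. As $C$ is smooth, $C_{n-1}$ extends locally to order $n$, and two local extensions differ by a section of $\N(-n)\*\Sym^nT$. Thus extensions of order one correspond to $k$-tuples $e_1,\ldots,e_k\in H^0(\N(-1))$. For $n\geq2$ there is an obstruction $o_n\in H^1(\N(-n))\*\Sym^nT$ to extending $C_{n-1}$, and by (Q2) there is at most one extension. In particular, an extension $X\subset\PP^{r+k}$ of $C$ is determined by its tuple $(e_i)$.

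We show that every tuple occurs. Assume that $C_{n-1}$ has been constructed. Every $q\in I_2$ lifts to a quadric $\tilde q$ of $\PP^{r+k}$ containing $C_{n-1}$. Indeed, a quadric containing $C_{j-1}$ restricts on $C_j$ to an element of $H^0(\O_C(2-j))\*\Sym^jT$. For $j=1,2$ this element is itself a quadric, which we subtract, and for $j>2$ it is zero. Now $\tilde q$ restricts on the local extensions of $C_{n-1}$ to local sections of $\O_C(2-n)\*\Sym^nT$, whose differences represent the pairing of $o_n$ with $q$. So this pairing vanishes for all $q$, and $o_n=0$ by (Q2).

Hence all $C_n$ exist, and they all lie in the scheme $X'$ defined by the quadrics $\tilde q$ containing $C_2$. By (Q1), we have $X'\cap\PP^r=C$ near $C$, so the tangent spaces of $X'$ along $C$ have dimension at most $k+1$. As $X'$ contains all $C_n$, it is smooth of dimension $k+1$ along $C$. Let $X$ be its component containing $C$. The linear section $X\cap\PP^r$ is connected, and $C$ is open and closed in it. So $X$ is the required extension.

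Filter the homogeneous coordinate ring $R_X$ by the order of vanishing along $C$. In degree $j$, the $i$-th graded piece embeds in $H^0(\O_C(j-i))\*\Sym^iT$, and is equal to it by normal generation. So the associated graded ring is $R_C[t_1,\ldots,t_k]$, and the $t_i$ form a regular sequence in $R_X$ with quotient $R_C$. Thus $X$ is arithmetically Cohen--Macaulay. Its singular locus misses $\PP^r$, hence has codimension at least two, and $X$ is normal. The same applies to its sections by linear spaces containing $\PP^r$.

Projectivities fixing $\PP^r$ act on the tuples by linear substitutions and by adding elements of $V^\vee$. If the $e_i$ are dependent modulo $V^\vee$, we may assume $e_k=0$, and $X$ is a cone by uniqueness. Conversely, if $X$ is a cone, a vertex is a singular point, so it lies outside $\PP^r$; taking it as the last coordinate point we get $e_k=0$. By \eqref{eq:coker}, nontrivial extensions in $\PP^{r+k}$ therefore correspond to $k$-dimensional subspaces of $(\coker\Phi_L)^\vee$, compatibly with taking linear sections. The whole space gives the variety in Theorem \ref{thm1}.
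\end{proof}

\section{Computing cohomology of twisted normal bundles}\label{sec:coh}

For a nonconstant morphism $f:C\to\PP^1$ we write
\[
A=f^*\O_{\PP^1}(1),\quad U=f^*H^0(\O_{\PP^1}(1))=\langle s_0,s_1\rangle,\quad B=L-A,\quad P=L+A.
\]
We call $f$ a \emph{good pencil} for $L$ if:
\begin{itemize}
\item[(G1)] $H^1(2A)=0$ and $\deg B\geq\deg A+2$;
\item[(G2)] the multiplication map $U\*H^0(L)\to H^0(P)$ is surjective;
\item[(G3)] $h^0(B)\geq8$, and every effective divisor of degree $4$ imposes independent conditions on $|B|$.
\end{itemize}
The aim of this section is the following result.

\begin{proposition}\label{prop:Q}
If $\gon(C)\geq3$ and $L$ has a good pencil, then $(C,L)$ has property (Q).
\end{proposition}

We need three lemmas. For line bundles $G,F$, let $R(G+F,F)$ be the kernel of the multiplication map $H^0(G+F)\*H^0(F)\to H^0(G+2F)$. The formula
\[
\theta_h(u\wedge v)=hu\*v-hv\*u
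\]
defines a map $\wedge^2H^0(F)\to R(G+F,F)$ if $h\in H^0(G)$, and a map $\wedge^2H^0(F-z)\to R(G+F,F)$ if $z\in C$ and $h\in H^0(G+z)$.

\begin{lemma}\label{lem:rel}
Assume that $H^1(G)=0$, that $F$ is globally generated, and that $u\in H^0(F)$ has reduced divisor $Y$. For $z\in Y$ choose $h_z\in H^0(G+z)\setminus H^0(G)$. Then the above multiplication map is surjective, and the map
\[
\bigl(H^0(G)\*H^0(F)/\langle u\rangle\bigr)\oplus\bigoplus_{z\in Y}H^0(F-z)/\langle u\rangle\longrightarrow R(G+F,F),
\]
given by $h\*v\mapsto\theta_h(u\wedge v)$ and $v\mapsto\theta_{h_z}(u\wedge v)$ respectively, is an isomorphism.
\end{lemma}

\begin{proof}
As $H^1(G)=0$, we have
\begin{equation}\label{eq:dec}
H^0(G+F)=uH^0(G)\oplus\bigoplus_{z\in Y}\CC\,uh_z,
\end{equation}
and $z$ is the only point of $Y$ where $uh_z$ does not vanish. The image of the multiplication map contains $uH^0(G+F)$ and surjects onto $H^0(\O_Y)$, so it is everything. Moreover, $R(G+F,F)$ projects isomorphically onto the kernel of the product $H^0(G+F)\*H^0(F)/\langle u\rangle\to H^0(\O_Y)$. By \eqref{eq:dec}, this kernel is the direct sum of $uH^0(G)\*H^0(F)/\langle u\rangle$ and the $uh_z\*H^0(F-z)/\langle u\rangle$. Finally, $\theta_h(u\wedge v)$ projects to $hu\*v$.
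\end{proof}

For the rest of the section we assume the hypotheses of Proposition \ref{prop:Q}.

\begin{lemma}\label{lem:green}
Let $F=B$ or $F=B-z$, with $z\in C$. Then the restriction $\wedge^2H^0(F)^\vee\to\Hom(\wedge^2M_F,\O_C)$ is bijective.
\end{lemma}

\begin{proof}
It is injective, because the subspaces $\wedge^2H^0(F-p)$ span $\wedge^2H^0(F)$. By (G3), $F$ embeds $C$ in $\PP^n$, with $n\geq6$, without trisecant lines. Since $\wedge^2M_F^\vee\simeq\wedge^{n-2}M_F\*F$, the cokernel is the Koszul group $K_{n-2,1}(C,F)$. By Green's $K_{p,1}$ theorem \cite[Thm.~3.c.1]{Gr}, this vanishes unless $\deg F\leq n+1$ or $C$ lies on a surface of minimal degree. The first case forces $g\leq1$. In the second the surface is a rational normal scroll, possibly a cone, whose rulings meet $C$ in at least $\gon(C)\geq3$ points. Both cases are impossible.
\end{proof}

Set $R=R(P,B)$. Lemma \ref{lem:rel}, with $G=2A$ and $F=B-p$, shows that
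\begin{equation}\label{eq:onto}
H^0(P-p)\cdot H^0(B-p)=H^0(2L-2p)\quad\text{for all }p\in C.
\end{equation}
Hence the spaces $R(P-p,B-p)$ are the fibers of a subbundle $\R\subset R\*\O_C$.

\begin{lemma}\label{lem:R}
The restriction $R^\vee\to\Hom(\R,\O_C)$ is bijective, and $\Hom(\R,B^{-1})=0$.
\end{lemma}

\begin{proof}
For $h\in H^0(2A+z)$ the map $\theta_h$ induces a homomorphism $\wedge^2M_{B-z}\to\R$. For $h\in H^0(2A)$ it induces $\wedge^2M_B\to\R$. The maps of the first kind already generate $\R$ and $R$. This follows from Lemma \ref{lem:rel}, since $H^0(2A)\subset H^0(2A+z)$ and the $\wedge^2H^0(F-z)$ span $\wedge^2H^0(F)$ for $F=B-p$ or $B$. As $\wedge^2M_{B-z}\*(B-z)$ is globally generated, we have $\Hom(\wedge^2M_{B-z},B^{-1})=0$. Hence $\Hom(\R,B^{-1})=0$. Moreover, the fibers of $\R$ span $R$, because those of $\wedge^2M_{B-z}$ span $\wedge^2H^0(B-z)$. So the restriction is injective.

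Let $\sigma:\R\to\O_C$. Choose $u\in H^0(B)$ with reduced divisor $Y$, and choose the $h_z$ as in Lemma \ref{lem:rel}. By Lemma \ref{lem:green}, $\sigma\circ\theta_h$ is the restriction of a unique linear form $\lambda_h$. It is defined on $\wedge^2H^0(B)$ and is linear in $h$ for $h\in H^0(2A)$, and it is defined on $\wedge^2H^0(B-z)$ for $h=h_z$. By Lemma \ref{lem:rel} there is $\lambda\in R^\vee$ with
\[
\lambda(\theta_h(u\wedge v))=\lambda_h(u\wedge v)
\]
for all these $h$ and all $v$ for which the right side is defined.

Now let $p\in Y$. Then $u$ is a section of $B-p$ with divisor $Y-p$. By Lemma \ref{lem:rel} again, the fiber $\R_p$ is spanned by the $\theta_h(u\wedge v)$, where either $h\in H^0(2A)$ and $v\in H^0(B-p)$, or $h=h_z$, $z\neq p$ and $v\in H^0(B-z-p)$. On these elements both $\sigma_p$ and $\lambda$ take the value $\lambda_h(u\wedge v)$. Thus $\sigma-\lambda$ maps $\R$ to $\O_C(-Y)\simeq B^{-1}$, and so it is zero.
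\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Q}]
The bundle $L=A+B$ is very ample. By (G2) and Lemma \ref{lem:rel}, we have $V\cdot U\cdot H^0(B)=H^0(2L)$. For $j\geq2$, Lemma \ref{lem:rel} gives $H^0(jL)\cdot H^0(B)=H^0(jL+B)$. By (G1) the bundle $jL+B-A$ is nonspecial, so $H^0(jL+B)\cdot U=H^0((j+1)L)$ by the base point free pencil trick. Hence $L$ is normally generated.

Set $V'=U\*H^0(B)$, let $\iota:V'\to V$ be the product, and define
\[
W=\ker\bigl(V\*V'\to H^0(2L)\bigr)\longrightarrow I_2,\qquad v\*v'\longmapsto v\cdot\iota(v')\in\Sym^2V.
\]
We will apply Lemma \ref{lem:M} to this map. Let $M'=\ker(V'\*\O_C\to L)$. By (G2) and the global generation of $B$, there are exact sequences
\begin{gather}
0\to M_B\to M_L\*U\to M_P\to0,\label{eq:s1}\\
0\to U\*M_B\to M'\to\O_C(B-A)\to0.\label{eq:s2}
\end{gather}
Similarly, we have $0\to H^0(B)\*H^0(B)\to W\to R\to0$. Here $u\*u'$ gives the quadric $(s_1u)(s_0u')-(s_0u)(s_1u')$, so $\Sym^2H^0(B)\subset W$ maps to zero in $I_2$.

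By \eqref{eq:onto} and \eqref{eq:s1}, the fibers at $p$ of $M_L\*U\*M_B$ and of $M_L\*M'$ both map onto $H^0(2L-2p)$. The kernels form subbundles $\K_1\subset\K_2$ of $W\*\O_C$, containing $\K_0=M_B\*M_B$, and
\[
\K_1/\K_0\simeq\R,\qquad\K_2/\K_1\simeq M_L(B-A).
\]

Evaluating one or the other factor gives a map $W\*\O_C\to(M_L\oplus M')\*L$ with kernel $\K_2$. Its image at $p$ consists of all pairs $(x,x')$ such that $x+\iota(x')$ vanishes twice at $p$. Indeed, this condition is necessary by the Leibniz rule. Conversely, trivialize $L$ at $p$ and take $v_0\in V$, $v_0'\in V'$ with value $1$ there. The product of $x\*v_0'+v_0\*x'$ lies in $H^0(2L-2p)$, so this tensor can be corrected to an element of $W$ by an element of $(M_L\*M')_p$. Now $x+\iota(x')$ is the differential at $p$ of the corresponding quadric, and the fiber of $\N^\vee(1)$ at $p$ is $H^0(L-2p)$. Hence $W\*\O_C\to\N^\vee(2)$ is surjective, which completes the proof of (Q1), and its kernel $\M$ satisfies
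\[
\M/\K_2\simeq M'\*L.
\]

We claim that $\Hom(\M/\K_1,\O_C)=0$. By \eqref{eq:s2}, $M'\*L$ is an extension of $2B$ by $U\*M_B(B+A)$, and neither has a nonzero map to $\O_C$. For a general divisor $D=p_1+\cdots+p_{r-1}$ there is an exact sequence
\[
0\to\O_C(D-L)\to M_L\to\textstyle\bigoplus\O_C(-p_i)\to0,
\]
cf.\ \cite[\S1.4]{La1}. So the dual of $M_L(B-A)$ is filtered by $2A-D$ and the $A-B+p_i$. The latter have negative degree by (G1). The former has no sections, since (G1) gives $h^0(2A)=2\deg A-g+1\leq\deg L-g-1\leq r-1$. This proves the claim.

Let $\sigma:\M\to\O_C$. We have $\K_0=\Sym^2M_B\oplus\wedge^2M_B$, and the first summand lies in the trivial subbundle $\Sym^2H^0(B)\*\O_C$ of $\M$. By this and Lemma \ref{lem:green}, after subtracting an element of $W^\vee$ we may assume that $\sigma$ vanishes on $\K_0$. By Lemma \ref{lem:R}, after subtracting an element of $R^\vee\subset W^\vee$ it vanishes on $\K_1$. Then $\sigma=0$ by the claim. So $W^\vee\to\Hom(\M,\O_C)$ is surjective. A linear form in its kernel vanishes on $\Sym^2H^0(B)$, on $\wedge^2H^0(B)$ by Lemma \ref{lem:green}, and then on $R$ by Lemma \ref{lem:R}. So the map is bijective.

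Finally, let $\sigma:\M\to L^{-1}$. It vanishes on $\Sym^2H^0(B)\*\O_C$. It vanishes on $\wedge^2M_B$, because $\wedge^2M_B\*B$ is globally generated and $\deg L>\deg B$. Since $L^{-1}\subset B^{-1}\subset\O_C$, it vanishes on $\K_1$ by Lemma \ref{lem:R}, and on $\M$ by the claim. Lemma \ref{lem:M} now gives (Q2).
\end{proof}

\section{Existence of good pencils}\label{sec:pencil}

The main result of this section is the following.

\begin{proposition}\label{prop:pencil}
Every admissible pair has a good pencil.
\end{proposition}

A dimension count is not available here, since on a curve of small gonality the pencils with base points form families of excess dimension. Instead we smooth base points, as one smooths the teeth of a comb in \cite{GHS}. We first show that a short divisor cannot be linearly related to many general points.

\begin{lemma}\label{lem:secant}
Let $M$ be a line bundle with $h^0(M)>n+2l$, and let $D$ be a general effective divisor of degree $n$. For every effective $Z$ of degree at most $l$, all but at most $2l$ points of $D$ are base points of $|K_C-M+D+Z|$. In particular, $h^1(M-D-Z)=h^1(M-D_0-Z)$ for some $0\leq D_0\leq D$ of degree at most $2l$.
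\end{lemma}

\begin{proof}
Assume the contrary, and write $D=z_1+\cdots+z_n$. After renumbering, on some analytic open subset of $C^n$ we can choose holomorphically a divisor $Z$ and a meromorphic section $\beta$ of $K_C-M$ with poles bounded by $D+Z$, this bound being attained at $z_1,\ldots,z_{2l+1}$. Fix a general point of the open set, and let $u\in H^0(M-D-2Z)$ and $i\leq2l+1$. We show that $u$ vanishes twice at $z_i$. This is clear if $z_i\in Z$. Otherwise $\partial\beta/\partial z_i$ has poles bounded by $D+z_i+2Z$, and has a double pole at $z_i$. The differential $u\cdot\partial\beta/\partial z_i$ has at most a simple pole at $z_i$ and no other pole. By the residue theorem it is holomorphic, so $u$ vanishes twice at $z_i$. Thus
\[
H^0(M-D-2Z)\subset H^0(M-D-z_1-\cdots-z_{2l+1}).
\]
The left side has dimension at least $h^0(M)-n-2l$. The right side has dimension $h^0(M)-n-2l-1$, as the $z_i$ are general. This is a contradiction.
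\end{proof}

From now on $(C,L)$ is admissible. Let $y$ be the maximum of $h^0$ over the line bundles of degree at most $N$, so that $1\leq y\leq N/300$. We will measure the special secant spaces of a line bundle $F$ by
\[
\psi(F)=\max\bigl\{h^1(F-Z)-\tfrac15\deg Z\ \big|\ Z\geq0,\ \deg Z\leq12y\bigr\}.
\]
A divisor attaining the maximum is called \emph{extremal} for $F$. We call $F$ \emph{tame} if $h^1(F-Z)\leq y$ for all $Z\geq0$ of degree at most $12y$. The function $\psi$ is upper semicontinuous, and tameness is an open condition. If $D\geq0$, then $\psi(F)\leq\psi(F-D)$, and $F$ is tame if $F-D$ is.

\begin{lemma}\label{lem:tame}
If $F$ is tame, then $0\leq\psi(F)\leq y$, and all extremal divisors have degree at most $5y$. One of them, denoted $Z(F)$, contains all the others. In particular, they are finite in number.
\end{lemma}

\begin{proof}
The first assertions are clear. Comparing the subspaces $H^0(K_C-F+Z)$ and $H^0(K_C-F+Z')$ with their sum and intersection, we get
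\[
h^1(F-\max\{Z,Z'\})+h^1(F-\min\{Z,Z'\})\geq h^1(F-Z)+h^1(F-Z').
\]
If $Z,Z'$ are extremal, then $\deg\max\{Z,Z'\}\leq10y$, so $\max\{Z,Z'\}$ is extremal too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pencil}]
Let $\Quot_a$ be the Quot scheme of invertible subsheaves of $\O_C^2$ of degree $-a$. Its points are pairs $(f,D)$, where $f:C\to\PP^1$ is a morphism and $D$ is an effective divisor of base points. With $A=f^*\O_{\PP^1}(1)$, the subsheaf is $\O_C(-A-D)$ and the quotient is $A\oplus\O_D$. Hence the tangent space at $(f,D)$ surjects onto $H^0(2A+D)$, and $\Quot_a$ is smooth there if $H^1(2A+D)=0$.

Composing a gonality pencil with an endomorphism of $\PP^1$, we obtain by (A1) a morphism $f_0$ of degree $\delta$, with $N/4<\delta\leq N/2$. Let $A_0=f_0^*\O_{\PP^1}(1)$ and set
\[
a_0=\delta+h^1(2A_0)+1=g-\delta+h^0(2A_0)\leq g-\delta+y,\qquad a_1=a_0+15y+1.
\]
By (A1), every line bundle $A'$ of degree at most $a_1$ satisfies
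\begin{equation}\label{eq:chi}
\chi(L-A')\geq\delta-N/10-16y-2>24y.
\end{equation}

For $a\geq a_0$, the pairs $(f_0,D)$ with $D$ general of degree $a-\delta$ are smooth points of $\Quot_a$. They lie on a single irreducible component $\Q_a$. Adding a base point maps $\Q_a\times C$ into $\Q_{a+1}$, because the image is irreducible and contains such smooth points.

A general point of $\Q_a$ is a morphism $f$ without base points, with $H^1(2A)=0$. Indeed, $H^1(2A_0+D-z)=0$ for all $z\in D$, so some $h\in H^0(2A_0+D)$ has a pole at every point of $D$. Consider an arc through $(f_0,D)$ whose tangent vector maps to $h$, given by pairs of sections $(s_0^\epsilon,s_1^\epsilon)$. If $f_0=(s_0:s_1)$, then near each point of $D$ the function $s_0s_1^\epsilon-s_1s_0^\epsilon$ is $\epsilon$ times a unit. So there are no base points for small $\epsilon\neq0$. The vanishing of $H^1(2A)$ follows from the semicontinuity of the obstruction space.

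\begin{claim}\label{cl:1}
Let $a_0\leq a\leq a_0+5y$, let $f\in\Q_a$ and $z\in C$ be general, and set $B=L-A$. Then $B$ and $B-z$ are tame, and they have the same $\psi$ and the same extremal divisors.
\end{claim}

\begin{proof}[Proof of the claim]
Let $D'$ be general of degree at most $a_1-\delta$, and let $Z\geq0$ have degree at most $12y$. By \eqref{eq:chi} and Lemma \ref{lem:secant}, we have
\[
h^1(L-A_0-D'-Z)=h^0(K_C-L+A_0+D_0+Z),\qquad\deg D_0\leq24y.
\]
The last bundle has degree at most $N/10+N/2+36y\leq N$. So $L-A_0-D'$ is tame. As $\Q_a$ is irreducible and tameness is open, $B-D$ is tame for general $D$ of degree $10y+1$. Hence $B$ and $B-z$ are tame as well.

Set $Z=Z(B-D)$. By \eqref{eq:chi} and Lemma \ref{lem:secant} with $l=5y$, some point of $D$ is a base point of $|K_C-B+D+Z|$. Since $Z$ is canonically attached to the unordered divisor $D$, the condition that the $i$-th point be a base point is constructible on $C^{10y+1}$, and these conditions are permuted by the symmetric group. So all points of a general $D$ are base points, that is, $h^1(B-D-Z)=h^1(B-Z)$. Therefore $\psi(B-D)\leq\psi(B)$, and for $z\in D$ we get $\psi(B)=\psi(B-z)=\psi(B-D)$. It follows that extremal divisors for $B$ are extremal for $B-z$, and those for $B-z$ are extremal for $B-D$. As $Z$ is extremal for $B$, we get $Z(B)=Z(B-z)=Z$. Finally, $h^0(B-Z')>0$ for the finitely many $0\leq Z'\leq Z(B)$, so $h^1(B-z-Z')=h^1(B-Z')$ for general $z$. The claim follows.
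\end{proof}

Let $\psi_a$ be the value of $\psi(L-A)$ at a general point of $\Q_a$. By semicontinuity and Claim \ref{cl:1},
\[
y\geq\psi_{a_0}\geq\psi_{a_0+1}\geq\cdots\geq\psi_{a_0+5y+1}\geq0.
\]
These are $5y+2$ multiples of $1/5$, so $\psi_a=\psi_{a+1}$ for some $a\leq a_0+5y$. Fix such an $a$ and a general $f\in\Q_a$, and use the notation of \S\ref{sec:coh}. We will prove that $f$ is good.

\begin{claim}\label{cl:2}
There is an extremal divisor $Z$ for $B$ such that, for general $z\in C$,
\[
H^0(2A+z)\cdot H^0(B-z-2Z)\subset U\cdot H^0(L-Z)\quad\text{in }H^0(P).
\]
\end{claim}

\begin{proof}[Proof of the claim]
Let $z$ be general and $h\in H^0(2A+z)$. The scheme $\Quot_{a+1}$ is smooth at $(f,z)\in\Q_{a+1}$. Take a smooth algebraic arc through this point, with parameter $\epsilon$, whose tangent vector maps to $h$. Twisting the universal subsheaf by $L$, we get line bundles $B_\epsilon\subset L\oplus L$, with $B_0=B-z$. For small $\epsilon$ they are tame, and
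\[
\psi_{a+1}\leq\psi(B_\epsilon)\leq\psi(B-z)=\psi_a.
\]
So $\psi(B_\epsilon)$ is constant. The divisors $Z_\epsilon=Z(B_\epsilon)$ form an algebraic family for small $\epsilon\neq0$; let $Z$ be their limit. By semicontinuity, $Z$ is extremal for $B-z$, hence for $B$, and $h^0(B_\epsilon-Z_\epsilon)=h^0(B-z-Z)$.

Thus any $u\in H^0(B-z-2Z)$ extends to a family of sections of $B_\epsilon-Z_\epsilon$. View it as a pair $(v_0(\epsilon),v_1(\epsilon))$ of sections of $L$ vanishing on $Z_\epsilon$. Since $v_i(0)$ vanishes on $2Z$, its derivative $\dot v_i$ at $\epsilon=0$ vanishes on $Z$. The description of the tangent space to the Quot scheme gives $hu=s_0\dot v_1-s_1\dot v_0\in U\cdot H^0(L-Z)$.

The divisor $Z$ may depend on $(z,h)$. But there are finitely many extremal divisors for $B$, so one of them works for a dense set of pairs $(z,h)$. By linearity, it works for general $z$ and all $h$.
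\end{proof}

Let $Z$ be as in Claim \ref{cl:2}, let $E$ be the base divisor of $|B-2Z|$, and set $Z_1=2Z+E$. If $0\leq E'\leq E$ and $\deg E'\leq2y$, then $\deg(2Z+E')\leq12y$ and $h^1(B-2Z-E')\geq h^1(B-Z)+\deg E'$. As $Z$ is extremal, this gives $4\deg E'\leq\deg Z\leq5y$. Consequently
\[
\deg E\leq\tfrac14\deg Z,\qquad\deg Z_1\leq\tfrac94\deg Z\leq N/10.
\]
The bundle $B-Z_1$ is globally generated. The divisor of a general section $u$ is therefore reduced, and consists of points $z$ to which Claim \ref{cl:2} applies. By \eqref{eq:dec}, the spaces $uH^0(2A+z)$ span $H^0(P-Z_1)$. Hence
\[
H^0(P-Z_1)\subset U\cdot H^0(L-Z)\subset H^0(P-Z).
\]
Multiplication by a section in $U$ not vanishing on $Z_1$ embeds $H^0(L-Z)/H^0(L-Z_1)$ in $H^0(P-Z)/H^0(P-Z_1)$. So the codimension $\gamma(Z)$ of $U\cdot H^0(L-Z)$ in $H^0(P-Z)$ is at most $h^1(L-Z_1)-h^1(L-Z)$.

Both $P$ and $P-Z$ have degree greater than $2g-2$. The exact sequence $0\to B-Z\to U\*(L-Z)\to P-Z\to0$, and the same one without $Z$, give
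\begin{equation}\label{eq:gamma}
h^1(B-Z)=\gamma(Z)+2h^1(L-Z),\qquad h^1(B)=\gamma(0)+2h^1(L).
\end{equation}
Using \eqref{eq:A3}, we obtain
\[
h^1(B-Z)\leq h^1(L-Z)+h^1(L-Z_1)\leq2h^1(L)+\tfrac{13}{80}\deg Z.
\]
Since $Z$ is extremal and $13/80<1/5$, it follows that $\psi(B)\leq2h^1(L)$. On the other hand $\psi(B)\geq h^1(B)$. By \eqref{eq:gamma} we conclude that $\gamma(0)=0$, which is (G2), and that $\psi(B)=h^1(B)$. The latter gives $h^1(B-Z')=h^1(B)$ whenever $Z'\geq0$ has degree $4$. Together with \eqref{eq:chi}, this is (G3). Finally, $\deg A\leq g-\delta+6y<g$, whereas $\deg B>g$ by \eqref{eq:chi}. So (G1) holds.
\end{proof}

\section{Curves on regular surfaces}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm1}]
Combine Propositions \ref{prop:pencil}, \ref{prop:Q} and \ref{prop:ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $m$ so large that Lemma \ref{lem:ample} applies, that $h^1(\T_S(-mH))=0$, and that the ideal of $S$ in the embedding by $|mH|$ is generated by quadrics. As $q(S)=0$, this embedding makes $S\subset\PP^{r+1}$ a nontrivial extension of $C$.

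(i) The normal and Euler sequences give $h^0(\N_{S/\PP^{r+1}}(-1))\leq r+2$. A smooth variety with this property, other than a quadric, has no nontrivial extension, by \cite[Thm.~0.1]{Lv}. So $S$ is the variety $X$ of Theorem \ref{thm1}, and $\cork\Phi_L=1$.

(ii) Near $0$, the pairs $(C_b,L_b)$ have property (Q), and $\cork\Phi_{L_b}\leq1$ by \eqref{eq:coker}. If the surfaces $S_b$ exist, the corank is $1$ by Proposition \ref{prop:ext}.

Conversely, assume that the corank is $1$ for all $b$ near $0$. Then $h^0(\N_b(-1))$ is constant, so the section defined by $S$ extends to a family $e_b\in H^0(\N_b(-1))$. The dimensions of $H^0(L_b)$, $I_2(C_b)$ and $H^i(\N_b(-2))$ are also constant, and the base is reduced. Hence the second order extensions and the quadrics $\tilde q$ in the proof of Proposition \ref{prop:ext} vary algebraically with $b$. These quadrics define a family $\mathcal X'$ of subschemes of $\PP^{r+1}$. Its central fiber is $S$, and its fiber over $b$ contains a surface extension of $C_b$. So $\mathcal X'$ has a reduced irreducible component $\mathcal X$ of dimension at least $3$ dominating the base curve. It is flat over the base, and its central fiber is a closed subscheme of $S$ of dimension at least two, hence is $S$. Thus, near $0$, the family $\mathcal X$ is smooth, and it equals $\mathcal X'$ by Nakayama's lemma. Its fibers are the required surfaces.
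\end{proof}

\section{Curves on Enriques surfaces}\label{sec:enr}

Let $(C,\eta)$ be a Prym curve with $\Cliff(C)\geq5$, and let $\pi:\widetilde C\to C$ be the associated double cover. Set $L=K_C+\eta$, which is very ample and nonspecial. The map $\mu_\eta$ is the anti-invariant part of the Wahl map of $\widetilde C$, and it restricts to a nonzero multiple of $\Phi_L$. Let $\N_K$ be the normal bundle of the canonical curve $C\subset\PP^{g-1}$. The surjectivity of $H^0(K_C)\*H^0(L)\to H^0(K_C+L)$ gives $H^0(\T_{\PP^{g-1}}|_C\*L^{-1})=0$. As in \eqref{eq:coker}, we get
\[
(\coker\mu_\eta)^\vee\subset(\coker\Phi_L)^\vee=\Hom(L,\N_K)\subset H^1(\T_C\*L^{-1}).
\]
This is the identification used in Theorem \ref{thm3}.

Assume that $C$ lies in the smooth locus of a normal surface $X$ with $h^1(\O_X)=h^2(\O_X)=0$, with normal bundle $L$. Then $H^0(K_X+C)\simeq H^0(K_C)$, so the adjoint map $\varphi:X\dashrightarrow\PP^{g-1}$ extends the canonical embedding. Its normal derivative $e:L\to\N_K$ is the class of the normal sequence of $C$ in $X$. A quadric $q$ belongs to $I_e$ if and only if $\varphi^*q\in H^0(2K_X+2C)$ vanishes twice along $C$.

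\begin{proof}[Proof of Theorem \ref{thm3}]
Assume first that $C$ lies on an Enriques surface $S$ with $K_S|_C\simeq\eta$, and let $\varphi$ and $e$ be as above. The class $\pi^*e$ is that of the normal sequence of $\widetilde C$ in the $K3$ cover, so it annihilates the image of the Wahl map \cite{BM}. Hence $e\in(\coker\mu_\eta)^\vee$.

Every half-fiber has degree at least $\gon(C)/2>3$ on $C$, so $|C|$ and $|C+K_S|$ are base point free. By the formula of Knutsen and Lopez \cite{KL}, the Clifford index of a general member of such a system depends only on its numerical class. Thus a general $C'\in|C+K_S|$ has $\Cliff(C')\geq5$. The map $\varphi$ embeds $C'$ as a Prym-canonical curve, which is therefore projectively normal \cite{GL} and an intersection of quadrics \cite{La1,LS}. Since $H^1(j(C+K_S))=0$ for all $j\geq0$, the section ring of $C+K_S$ is generated in degree one, and the quadrics containing $\varphi(S)$ cut out $\varphi(S)$ and at most finitely many other points. In particular, $\varphi$ is birational onto a normal surface, so $e\neq0$. Moreover, some quadric $q_0$ pulls back to the divisor $2C$. The space $I_e$ contains $q_0$ and all quadrics containing $\varphi(S)$. So its base locus is the union of $C$ and a finite set.

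Conversely, let $e$ be as in the statement. The curve $\widetilde C$ has genus at least $21$ and gonality at least $7$, so $\Cliff(\widetilde C)\geq3$. For such a curve, every section of $\N_{\widetilde C/\PP^{2g-2}}(-1)$ comes from a unique surface extension $\widetilde X\subset\PP^{2g-1}$ of the canonical model, and $\widetilde X$ is normal and arithmetically Gorenstein \cite{W2,ABS,CDS}. Apply this to a section lifting $\pi^*e$ which is an eigenvector for the covering involution. By uniqueness, the involution extends to $\widetilde X$. The quotient $X$ is normal with $h^1(\O_X)=0$, and contains $C$ as an ample divisor in its smooth locus. The normal bundle of $C$ is $K_C$ or $L$, and the class of its normal sequence pulls back to a nonzero multiple of $\pi^*e$. Since $\pi^*e$ lies in the summand $H^1(\T_C\*L^{-1})$ of $H^1(-2K_{\widetilde C})$, the normal bundle is $L$ and the class is proportional to $e$. Thus $K_X|_C\simeq\eta$. As $C$ is ample, $K_X\cdot C=0$ and $\eta\neq0$, we get $h^2(\O_X)=h^0(K_X)=0$.

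Since $e\neq0$, the image of the adjoint map $\varphi$ is a surface containing $C$. By assumption, some $q\in I_e$ does not vanish on it. The divisor of $\varphi^*q$ is $2C$ plus an effective divisor in $|2K_X|$. The latter has degree zero on $C$, so it is empty. Hence $2K_X\sim0$. Moreover, $\varphi^*q$ is a sum of products of sections of $K_X+C$, so the product $\omega_X\*\omega_X\to\O_X(2K_X)\simeq\O_X$ is surjective off $C$. Therefore $\omega_X$ is invertible.

Let $\rho:S\to X$ be the minimal resolution. Then $K_S=\rho^*K_X-\Delta$, with $\Delta\geq0$ exceptional, and $\rho^*K_X$ has order two. If $\Delta=0$, then $X$ has only rational double points, so $q(S)=0$ and $S$ is the required Enriques surface. Assume $\Delta>0$. Then $S$ has Kodaira dimension $-\infty$ and has torsion in its Picard group. So it is ruled over a curve $\Gamma$ of positive genus, and $\rho^*K_X$ is the pullback of a nontrivial line bundle on $\Gamma$. The divisor $\Delta$ has degree two on the fibers; let $\Delta_0$ be a component dominating $\Gamma$. As $\rho^*K_X$ is trivial on $\Delta_0$, the map $\Delta_0\to\Gamma$ is not birational. Hence $\Delta_0$ has multiplicity one in $\Delta$, and
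\[
2p_a(\Delta_0)-2=-(\Delta-\Delta_0)\cdot\Delta_0\leq0.
\]
So $\Gamma$ is elliptic and $\eta$ is pulled back from $\Gamma$, contrary to the hypothesis.
\end{proof}

\end{document}
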